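# A Lefschetz theorem and the fundamental group of symplectic 4-manifolds with b⁺ = 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M,\omega)$ be a closed integral symplectic 4-manifold with $b^+=1$ that is neither rational nor ruled. We show that a single adjoint class, $K+[\omega]$ or $K+2[\omega]$, has the following property. For every symplectic surface $D$, the class contains a symplectic surface $C$ such that $\pi_1(C\setminus D)\to\pi_1(M\setminus D)$ is onto. By the same method, the fundamental group of any symplectic 4-manifold of general type with $b^+=1$ is generated by at most 30 elements.

## §1. Introduction

Let $(M,\omega)$ be a closed connected symplectic 4-manifold with canonical class $K$ and $b^+=1$. Such manifolds are the symplectic counterparts of algebraic surfaces with $p_g=0$, and it is natural to ask how much of the boundedness of those surfaces survives.

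At the level of cohomology, Li and Liu [LL] showed that it survives completely. The canonical class is unique up to sign and diffeomorphism, and the symplectic cone is determined by the exceptional classes. They offered the first statement as evidence that a 4-manifold has only finitely many deformation classes of symplectic forms.

That finiteness question is not settled here, and our results fall short of it. We prove a boundedness theorem for the first invariant beyond cohomology, the fundamental group.

Minimal algebraic surfaces of general type with $p_g=0$ form finitely many families [Gi], so they have only finitely many fundamental groups. In the symplectic category every finitely presented group occurs if $b^+$ is unrestricted [Go]. Luttinger surgery produces many groups even when $b^+=1$; see Akhmedov and Zhang [AZ]. We show that these groups are nevertheless constrained.

The constraint comes from an effective Lefschetz hyperplane theorem. By a *divisor* we mean a finite union $D$, possibly empty, of closed curves that are holomorphic for some $\omega$-compatible almost complex structure. Every embedded symplectic surface, connected or not, is a divisor. If $M$ is neither rational nor ruled, then $b_1$ is 0 or 2.

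**Theorem 1.** *Let $(M,\omega)$ have $b^+=1$ and integral symplectic class, and suppose that it is neither rational nor ruled. Put $A=K+[\omega]$ if $b_1=0$, and $A=K+2[\omega]$ if $b_1=2$. Then for every divisor $D$ there is a connected embedded symplectic surface $C$ in the class $A$, meeting $D$ transversally and positively, such that*
$$\pi_1(C\setminus D)\longrightarrow \pi_1(M\setminus D)$$
*is surjective.*

Note that $A$ does not depend on $D$. Write $\operatorname{rk}G$ for the least number of generators of a group $G$.

**Corollary 1.** *In the setting of Theorem 1,*
$$\operatorname{rk}\pi_1(M\setminus D)\le 2+A\cdot(A+K)+A\cdot D .$$
*In particular the rank is bounded over all symplectic surfaces $D$ in a fixed homology class.*

Theorem 1 is a special case of Theorem 4.4, which allows any sufficiently positive class in place of $[\omega]$ and does not require integrality. Choosing that class economically gives bounds that do not involve the symplectic class.

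**Theorem 2.** *Let $(M,\omega)$ be minimal with $b^+=1$, and neither rational nor ruled. Then $M$ contains a connected embedded symplectic surface of genus $g$ whose fundamental group surjects onto $\pi_1(M)$, where $g$ is as follows.*

1. *If $K^2>0$ and $b_1=0$, then $g=K^2+4$ when $K^2\le 8$, and $g=15$ when $K^2=9$.*
2. *If $K^2>0$ and $b_1=2$, then $g=7$.*
3. *If $K$ is torsion, then $g=2$ when $b_1=0$, and $g=3$ when $b_1=2$.*
4. *If $K^2=0$ and $K$ is, modulo torsion, $k\ge1$ times a primitive class, then $2g\le 3k+5$.*

Recall that $M$ is of *general type* if its minimal model has $K^2>0$ and $K\cdot[\omega]>0$.

**Corollary 2.** *The fundamental group of a closed symplectic 4-manifold of general type with $b^+=1$ is generated by at most 30 elements.*

No residual finiteness is assumed. The general type hypothesis cannot be dropped, and the linear growth in part 4 of Theorem 2 is of the correct order (Remark 5.2).

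We now describe the earlier work that we use or parallel. Donaldson [D] proved the Lefschetz property for his surfaces in the class $k[\omega]$, for every $b^+$, but only when $k$ exceeds a bound that depends on the geometry of $\omega$. For $b^+=1$, the existence of connected symplectic surfaces in the classes that we use is due to Li and Liu [LL, Propositions 4.2 and 4.3]. Dorfmeister and Li [DL] made these surfaces transverse to a given symplectic surface, building on Biran [Bi] and McDuff [Mc1]. Our §3 is a variant of their dimension counts. Those results do not address the fundamental group.

Controlling $\pi_1$ by lifting a moving family of curves to a covering space is a classical idea in algebraic geometry; see Nori [N] and Kollár [Ko]. Pieloch [P] used genus zero Gromov–Witten invariants to bound the fundamental groups of rationally connected symplectic manifolds. The new step here is Proposition 4.3. It shows, by positivity of intersections, that the curves lifting to any given non-trivial connected cover contribute an even number to the Gromov–Taubes invariant. The cover may be infinite, and it may be branched along $D$.

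The paper is organized as follows. In §2 we recall the facts that we need about Gromov–Taubes invariants and transversality. In §3 we describe the curves in an adjoint class as one point constraint moves. In §4 we prove the Lefschetz theorem, and deduce Theorem 1 and Corollary 1. In §5 we prove Theorem 2 and Corollary 2.

**Conventions.** Throughout, $b^+(M)=1$. Then $b_1$ is even, and we put $q=b_1/2$. We identify homology and cohomology by Poincaré duality. A *$J$-curve* is the image of a simple $J$-holomorphic map from a closed connected Riemann surface, and its genus is the genus of the domain. A *$J$-cycle* is a finite sum of distinct $J$-curves with positive integer multiplicities. For an integral class $e$ we set
$$d(e)=\tfrac12(e\cdot e-K\cdot e),\qquad g(e)=1+\tfrac12(e\cdot e+K\cdot e).$$
We write $\mathcal E_\omega$ for the set of classes of embedded symplectic spheres of square $-1$.

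## §2. Gromov–Taubes invariants and generic almost complex structures

### §2.1. The intersection form and the canonical class

The *forward cone* is the component of $\{e\in H^2(M;\mathbb R): e^2>0\}$ that contains $[\omega]$. The following is elementary Lorentzian geometry.

**Lemma 2.1** (light cone lemma). *If $u,v$ are non-zero real classes in the closure of the forward cone, then $u\cdot v\ge0$. Equality holds only if $u^2=v^2=0$ and $v$ is a positive multiple of $u$.*

**Theorem 2.2** ([Liu], [Mc2]). *Suppose that $M$ is neither rational nor ruled. Then it is the blow-up of a minimal symplectic manifold $(M_0,\omega_0)$ with $K_0^2\ge0$ and $K_0\cdot[\omega_0]\ge0$. If $E_1,\dots,E_l$ are the exceptional classes of the blow-up, then*
$$K=K_0+\sum E_i,\qquad [\omega]=[\omega_0]-\sum a_iE_i,\qquad a_i>0 .$$

Since $b^+=1$, we have
$$K_0^2=9-4b_1-b^-(M_0).\tag{2.1}$$
So $b_1\in\{0,2\}$ for such manifolds.

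### §2.2. The invariant

Let $e$ be an integral class with $d(e)\ge q$. Let $\gamma_1,\dots,\gamma_{2q}$ be disjoint embedded loops representing a basis of $H_1(M;\mathbb Z)/\text{torsion}$. Choose a generic compatible $J$, a generic set of $d(e)-q$ points, and generic representatives of the loops.

The Gromov–Taubes invariant $Gr(e)(\gamma_1\wedge\dots\wedge\gamma_{2q})$ is a weighted count of embedded, possibly disconnected, $J$-holomorphic submanifolds in the class $e$ that contain the points and meet the loops [T2], [T3]. A connected submanifold of positive square has weight $\pm1$.

**Theorem 2.3.** *Suppose that $d(e)\ge q$, that $(e-K)\cdot[\omega]>0$, and that $e\cdot E\ge-1$ for all $E\in\mathcal E_\omega$. Then $Gr(e)(\gamma_1\wedge\dots\wedge\gamma_{2q})=\pm1$.*

This is the combination of three known results, all recalled in [LL, §2 and Lemma 3.3].

* The wall crossing number with this insertion is $\pm1$ [LL1].
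* The Seiberg–Witten invariant of $e$ in the non-symplectic chamber vanishes. Indeed, by charge conjugation it equals, up to sign, the invariant of $K-e$ in the symplectic chamber, and $K-e$ has negative area [T1].
* The invariant in the symplectic chamber equals $Gr$ ([T3]; see also [LL2]).

### §2.3. Genericity relative to a divisor

Let $D$ be a divisor, holomorphic for the compatible structure $J_0$. It has finitely many singular points, among which we count the intersections of different components. Let $\mathcal J_D$ be the space of compatible almost complex structures that agree with $J_0$ at the points of $D$. Then $D$ is $J$-holomorphic for every $J\in\mathcal J_D$.

We say that an embedded surface is *transverse to $D$* if it meets $D$ only at smooth points of $D$, and does so transversally.

**Lemma 2.4.** *There is a residual set of $J\in\mathcal J_D$ with the following properties, for every class $B$ and every genus $h$.*

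1. *The $J$-curves of genus $h$ in the class $B$ that are not contained in $D$ form a smooth manifold of dimension $2(h-1-K\cdot B)$. This manifold is empty if the number is negative.*
2. *Among the embedded ones, those not transverse to $D$ lie in the image of a countable union of manifolds of dimension $2(h-1-K\cdot B)-2$.*

*Proof.* This is standard; see [MS, Chapter 3], the appendix of [DL], and [CM, §6] for tangency conditions. A curve not contained in $D$ has injective points in $M\setminus D$. Variations of $J$ supported near such a point make the universal moduli space smooth, which gives part 1.

For embedded curves with one marked point, the same variations make the evaluation of the tangent line a submersion to the 6-dimensional bundle of complex tangent lines of $M$. The tangent lines of $D$ have codimension 4 in this bundle, and so do the fibres over the singular points of $D$. The marked point adds 2 to the dimension. Part 2 now follows from the Sard–Smale theorem. ∎

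From now on, $J$ is as in Lemma 2.4. For a $J$-curve $C\not\subset D$ of genus $h$, put $\iota(C)=h-1-K\cdot C$, so that $\iota(C)\ge0$.

The adjunction formula reads $g(C)=h+\delta(C)$, where $\delta(C)\ge0$ and $\delta(C)=0$ exactly when $C$ is embedded. Hence
$$\iota(C)=d(C)-\delta(C),\qquad C^2=\iota(C)+(h-1)+2\delta(C).\tag{2.2}$$
So either $C^2\ge0$, or $C$ is an embedded sphere with $C^2=-1$ and $\iota(C)=0$.

## §3. Curves in an adjoint class

**Definition 3.1.** Let $A$ be an integral class, and put $L=A-K$. The pair $(A,D)$ is *admissible* if the following hold.

1. As a real class, $L$ is non-zero and lies in the closure of the forward cone.
2. $L\cdot E>0$ for all $E\in\mathcal E_\omega$, and $L\cdot D_j>0$ for every irreducible component $D_j$ of $D$.
3. $A^2>0$ and $d(A)\ge q+1$.

Fix an admissible pair, and write $d=d(A)=\frac12A\cdot L$.

**Lemma 3.2.** *Let $Z$ be a $J$-cycle in the class $A$, and let $C_1,\dots,C_r$ be its distinct components that are not contained in $D$. Then*
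$$\sum_i\iota(C_i)\le d-1,$$
*unless $Z$ is a single embedded curve of multiplicity one that is not contained in $D$.*

*Proof.* Call $C_i$ *free* if $C_i^2\ge0$. Let $P$ be the sum of the free components, each taken once, and let $R=Z-P$. The other $C_i$ have $\iota(C_i)=0$. So (2.2) and positivity of intersections give
$$\sum_i\iota(C_i)\le\sum_{\text{free}}d(C_i)\le d(P).\tag{3.1}$$
Equality holds throughout only if the free components are embedded and pairwise disjoint.

Since $P-K=L-R$, we have
$$d-d(P)=\tfrac12\,(R\cdot L+R\cdot P).\tag{3.2}$$
A free component meets every component of $Z$, itself included, non-negatively. Thus $R\cdot P\ge0$.

Each component of $R$ is a component of $D$, an exceptional sphere, or a free curve. By admissibility, $L$ is positive on the first two kinds. By Lemma 2.1 it is non-negative on the third. Thus $R\cdot L\ge0$.

Suppose that $R\ne0$. If $R\cdot L>0$, then (3.2) is positive. If $R\cdot L=0$, then every component of $R$ is free and orthogonal to $L$. Lemma 2.1 then gives $R=\lambda L$ in real cohomology with $\lambda>0$, and
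$$R\cdot P=\lambda\,L\cdot(A-R)=2\lambda d>0 .$$
In both cases $d(P)\le d-1$, and the lemma follows from (3.1).

Suppose that $R=0$ and $\sum\iota(C_i)=d$. Then $Z$ is a disjoint union of embedded free curves, each of multiplicity one. If there were two or more, Lemma 2.1 would force all of them to have square zero. This contradicts $A^2>0$. ∎

We impose $d-q\ge1$ point constraints $x,x_2,\dots,x_{d-q}$ and $2q$ loop constraints $\gamma_1,\dots,\gamma_{2q}$ as in §2.2. All of them are taken in $M\setminus D$, which is possible because $D$ has codimension 2. Only the point $x$ will be moved.

For $z\in M\setminus D$, let $\mathcal M(z)$ be the set of $J$-cycles in the class $A$ that contain $z,x_2,\dots,x_{d-q}$ and meet every $\gamma_i$. An element of $\mathcal M(z)$ includes a choice of intersection point with each $\gamma_i$. Call a cycle *good* if it is a single embedded curve of multiplicity one that is transverse to $D$.

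**Proposition 3.3.** *For a generic choice of the constraints, the following hold.*

1. *The set $\mathcal M(x)$ consists of an odd number of good curves.*
2. *Every element of $\pi_1(M\setminus D,x)$ is represented by a smooth loop $\ell:[0,1]\to M\setminus D$ for which*
$$\mathcal W_\ell=\{(t,C): C\in\mathcal M(\ell(t))\}$$
*consists of good curves and is a compact 1-manifold. Its boundary is $(\{0\}\times\mathcal M(x))\sqcup(\{1\}\times\mathcal M(x))$.*

*Proof.* The constraints lie in $M\setminus D$, so a cycle can meet them only along components not contained in $D$. Containing a given point is a condition of real codimension 2, and meeting a given loop is a condition of real codimension 1. The total codimension is
$$2(d-q)+2q=2d .$$

Consider the cycles in the class $A$ that are not good. By Lemmas 3.2 and 2.4, their collections of components not contained in $D$ are parametrized by countably many manifolds of dimension at most $2d-2$. The good curves form a manifold of dimension $2d$.

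Add marked points, distribute the constraints among the components in all possible ways, and apply Sard's theorem to the resulting countably many evaluation maps. For generic constraints, $\mathcal M(x)$ is then a transversely cut out 0-manifold of good curves, each meeting each $\gamma_i$ once.

Next perturb $\ell$, keeping its end points fixed, so that it is transverse to the same evaluation maps. The cycles that are not good are still avoided, because
$$(2d-2)+1-2d<0 .$$
So $\mathcal W_\ell$ is a 1-manifold of good curves with the stated boundary.

To prove compactness, take a sequence in $\mathcal W_\ell$. A subsequence Gromov converges to a stable map of arithmetic genus $g(A)$. Its image cycle belongs to $\mathcal M(\ell(t))$ for some $t$, and so is an embedded curve of genus $g(A)$ and multiplicity one. Thus the stable map has exactly one non-constant component, and that component carries all of the genus. Stability excludes any further component, so the convergence is smooth. Hence $\mathcal W_\ell$ is compact. In the same way, $\mathcal M(x)$ is finite.

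It remains to find the parity. Perturb $J$ and the constraints slightly, so that they become generic in the sense of §2.2; the divisor need not remain holomorphic. By the compactness argument just given, every submanifold counted by $Gr(A)$ is connected and is smoothly close to an element of $\mathcal M(x)$. By the implicit function theorem, there is exactly one such submanifold near each element. So
$$\#\mathcal M(x)\equiv Gr(A)(\gamma_1\wedge\dots\wedge\gamma_{2q})\pmod 2 .$$
We have $L\cdot[\omega]>0$, and $A\cdot E=L\cdot E-1\ge0$ for $E\in\mathcal E_\omega$. By Theorem 2.3 the right-hand side is odd. ∎

## §4. The Lefschetz theorem

We keep the data of Proposition 3.3, and put $\pi=\pi_1(M\setminus D,x)$. For $C\in\mathcal M(x)$, let $H_C\subset\pi$ be the image of $\pi_1(C\setminus D,x)$.

### §4.1. Lifting curves to a covering space

Fix a subgroup $H\subset\pi$, of finite or infinite index. Let $p:Y^\circ\to M\setminus D$ be the corresponding connected covering, with base point $y_0$ over $x$. We extend it across $D$ wherever it is unramified.

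Let $U$ be a small ball around a smooth point of $D$, with $(U,U\cap D)\cong(B^4,B^2)$. Then $\pi_1(U\setminus D)\cong\mathbb Z$ is generated by a meridian. For each component of $p^{-1}(U\setminus D)$ on which $p$ is one-to-one, attach a copy of $U$ along that component.

These attachments are compatible with shrinking $U$. Two different added points over the same point of $D$ come from different components, so they have disjoint neighbourhoods. We obtain an oriented 4-manifold $Y\supset Y^\circ$, in general non-compact, and a local diffeomorphism $p:Y\to M$. We give $Y$ the almost complex structure $p^*J$. If $D$ is empty, then $Y=Y^\circ$.

**Lemma 4.1.** *Let $C$ be a good curve. Every lift of the inclusion $C\setminus D\to M\setminus D$ to $Y^\circ$ extends to a lift of $C$ to $Y$. Its image $\widetilde C$ is a compact embedded holomorphic curve. It is a connected component of $p^{-1}(C)$, and $\widetilde C\cdot\widetilde C=A^2$.*

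*Proof.* A small circle in $C$ around a point of $C\cap D$ is a meridian of $D$, because $C$ is transverse to $D$. This circle lifts to a closed loop. So the component of $p^{-1}(U\setminus D)$ that contains the lifted loop maps one-to-one, and the lift extends over the puncture.

The map $p$ is a local diffeomorphism and is injective on the compact set $\widetilde C$. It therefore identifies a neighbourhood of $\widetilde C$ with a neighbourhood of $C$. The remaining assertions follow. ∎

For $a\in H_2(Y;\mathbb Z)$ and $y\in p^{-1}(x)$, let $n(a,y)\in\mathbb Z/2$ be the number of $C\in\mathcal M(x)$ that have a lift through $y$ in the class $a$. A lift through a given point is unique when it exists. Moreover, $C$ lifts through $y_0$ exactly when $H_C\subset H$. Therefore
$$\#\{C\in\mathcal M(x):H_C\subset H\}\equiv\sum_a n(a,y_0)\pmod2,\tag{4.1}$$
and only finitely many terms are non-zero.

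**Lemma 4.2.** *The number $n(a,y)$ does not depend on $y\in p^{-1}(x)$.*

*Proof.* Let $y,y'\in p^{-1}(x)$. Since $Y^\circ$ is connected, there is a loop $\ell$ as in Proposition 3.3 whose lift $\tilde\ell$ runs from $y$ to $y'$. Let $\mathcal W_a\subset\mathcal W_\ell$ be the set of pairs $(t,C)$ such that $C$ has a lift through $\tilde\ell(t)$ in the class $a$.

We claim that $\mathcal W_a$ is a union of components of $\mathcal W_\ell$. Let $(t_s,C_s)$ be an arc in $\mathcal W_\ell$. All the $C_s$ are embedded and transverse to $D$. So they can be parametrized by a smooth family of embeddings $u_s:\Sigma\to M$ such that

* the finite set $S=u_s^{-1}(D)$ is independent of $s$, and
* a fixed point $\sigma\in\Sigma\setminus S$ satisfies $u_s(\sigma)=\ell(t_s)$.

Suppose that one $u_s|_{\Sigma\setminus S}$ has a lift sending $\sigma$ to $\tilde\ell(t_s)$. By homotopy lifting, all of them do. The extensions given by Lemma 4.1 depend continuously on $s$, because near each puncture they lie in a locally constant sheet. They are therefore homotopic in $Y$ and represent the same class. This proves the claim.

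Thus $\mathcal W_a$ is a compact 1-manifold. It has $n(a,y)$ boundary points over $t=0$ and $n(a,y')$ over $t=1$, modulo 2. So these two numbers agree. ∎

### §4.2. The vanishing argument

**Proposition 4.3.** *If $H$ is a proper subgroup of $\pi$, then the number of $C\in\mathcal M(x)$ with $H_C\subset H$ is even.*

*Proof.* By (4.1) it suffices to show that $n(a,y_0)=0$ for every $a$. Suppose instead that $n(a,y_0)=1$. Then some $C\in\mathcal M(x)$ has a lift $C_0$ through $y_0$ in the class $a$. By Lemma 4.1,
$$a\cdot a=A^2>0 .$$

Put
$$B=p^{-1}(C)\setminus C_0 .$$
The set $p^{-1}(C)$ is a closed holomorphic submanifold of $Y$, and $C_0$ is one of its components. So $B$ is a properly embedded holomorphic submanifold of $Y$, possibly non-compact and disconnected. Its intersection number with a compact 2-cycle depends only on the homology class of that cycle. Since $B$ is disjoint from $C_0$,
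$$a\cdot B=0 .$$

Because $H$ is proper, there is a point $y_1\in p^{-1}(x)$ different from $y_0$. The curve $C_0$ has only one point over $x$, so $y_1\in B$. By Lemma 4.2, $n(a,y_1)=1$. Hence there is a compact connected holomorphic curve $C_1\subset Y$ in the class $a$ that passes through $y_1$.

If $C_1$ is not contained in $B$, then $C_1\cap B$ is finite and contains $y_1$. Positivity of intersections gives $a\cdot B>0$, a contradiction.

If $C_1$ is contained in $B$, then it is disjoint from $C_0$. This gives $a\cdot a=C_0\cdot C_1=0$, again a contradiction. ∎

**Theorem 4.4.** *Let $(M,\omega)$ be a closed symplectic 4-manifold with $b^+=1$, and let $(A,D)$ be admissible. Then there is a connected embedded symplectic surface $C$ of genus $g(A)$ in the class $A$, meeting $D$ transversally and positively, such that $\pi_1(C\setminus D)\to\pi_1(M\setminus D)$ is surjective. Consequently*
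$$\operatorname{rk}\pi_1(M\setminus D)\le 2g(A)+A\cdot D .$$

*Proof.* Let $H_1,\dots,H_m$ be the proper subgroups of $\pi$ that occur as $H_C$ for some $C\in\mathcal M(x)$. For a subgroup $H$, let $N(H)$ be the number of $C\in\mathcal M(x)$ with $H_C\subset H$.

We have $H_C\ne\pi$ exactly when $H_C$ is contained in some $H_i$. By inclusion and exclusion,
$$\#\{C\in\mathcal M(x): H_C\neq\pi\}=\sum_{\emptyset\ne I\subset\{1,\dots,m\}}(-1)^{|I|+1}\,N\Big(\bigcap_{i\in I}H_i\Big).$$
Each intersection on the right is a proper subgroup, so each term is even by Proposition 4.3. By Proposition 3.3, $\#\mathcal M(x)$ is odd. Hence an odd number of curves $C\in\mathcal M(x)$ have $H_C=\pi$.

Such a curve is embedded and $J$-holomorphic. It is therefore symplectic, has genus $g(A)$, and meets $D$ positively. Finally, $C\setminus D$ is a surface of genus $g(A)$ with $A\cdot D$ punctures, which gives the bound on the rank. ∎

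*Proof of Theorem 1 and Corollary 1.* By Theorem 2.2 and (2.1), $q$ is 0 or 1. We check that $(A,D)$ is admissible for $L=(q+1)[\omega]$.

The first two conditions of Definition 3.1 hold because symplectic spheres and holomorphic curves have positive area.

In the notation of Theorem 2.2, integrality gives $a_i\ge1$. Hence
$$K\cdot[\omega]=K_0\cdot[\omega_0]+\sum a_i\ge l,\qquad K^2=K_0^2-l\ge-l .$$
If $q=0$, then $d(A)=\frac12(K\cdot[\omega]+[\omega]^2)$ is a positive integer. If $q=1$, then $d(A)=K\cdot[\omega]+2[\omega]^2\ge2$. In both cases $d(A)\ge q+1$.

Moreover $K\cdot A=K^2+(q+1)K\cdot[\omega]\ge0$, and so $A^2=2d(A)+K\cdot A>0$.

Theorem 4.4 now gives both statements, since $2g(A)=2+A\cdot(A+K)$. ∎

## §5. Generators of the fundamental group

In this section $M$ is minimal and is neither rational nor ruled. So $\mathcal E_\omega$ is empty. By Theorem 2.2, $K$ is either torsion or a non-zero class in the closure of the forward cone.

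We work in the unimodular lattice $H^2(M;\mathbb Z)/\text{torsion}$, in which $K$ is characteristic. Any integral lift of a lattice class will serve as $L$.

**Lemma 5.1.** *Suppose that $b_1=0$ and $1\le K^2\le8$. Then there is a class $L$ in the closure of the forward cone with $L^2=0$ and $K\cdot L=2$.*

*Proof.* By (2.1), the lattice has signature $(1,n)$ with $n=9-K^2$, so $1\le n\le 8$.

Suppose first that the lattice is even. Then $n=1$, and it is a hyperbolic plane, with a basis $u,v$ of null classes in the closure of the forward cone. The class $K$ is divisible by 2 and has square 8, so $K=2u+2v$. Take $L=u$.

Now suppose that the lattice is odd. It has an orthogonal basis $h,e_1,\dots,e_n$, with $h^2=1$, $e_i^2=-1$ and $h$ in the forward cone. Write $K=\alpha h-\sum\beta_ie_i$. Then $\alpha>0$ and all the coefficients are odd. Choose the basis so that $\alpha$ is as small as possible, and then arrange that $\beta_1\ge\dots\ge\beta_n\ge1$. We show that $\alpha=3$ and that every $\beta_i$ is 1.

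If $n=1$, this follows from $\alpha^2-\beta_1^2=8$.

If $n=2$, reflection in $h-e_1-e_2$ replaces $\alpha$ by $\alpha+2(\alpha-\beta_1-\beta_2)$. By minimality and parity, $\alpha\ge\beta_1+\beta_2+1$. Therefore
$$7=K^2\ge2\beta_1\beta_2+2\beta_1+2\beta_2+1,$$
which forces $\beta_1=\beta_2=1$ and $\alpha=3$.

If $n\ge3$, reflection in $h-e_1-e_2-e_3$ shows in the same way that $\alpha\ge\beta_1+\beta_2+\beta_3$. Therefore
$$9-n=K^2\ge2(\beta_1\beta_2+\beta_1\beta_3+\beta_2\beta_3)-(n-3)\beta_3^2\ge(9-n)\beta_3^2 .$$
Equality must hold throughout. This forces $\beta_1=\beta_2=\beta_3=1$, hence every $\beta_i=1$, and $\alpha=3$.

In each case take $L=h-e_1$. ∎

*Proof of Theorem 2.* We apply Theorem 4.4 with $D=\emptyset$ and $A=K+L$. In each case we exhibit a non-zero class $L$ in the closure of the forward cone with $A^2>0$ and $d(A)\ge q+1$.

*Case 1: $K^2>0$ and $b_1=0$.* If $K^2\le8$, take $L$ from Lemma 5.1. Then $A^2=K^2+4$ and $K\cdot A=K^2+2$. So $d(A)=1$ and $g(A)=K^2+4$.

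If $K^2=9$, the lattice has a forward generator $h$ of square 1, and $K=3h$. Take $L=h$. Then $A=4h$, $d(A)=2$ and $g(A)=15$.

*Case 2: $K^2>0$ and $b_1=2$.* By (2.1), $K^2=1$. Take $L=2K$. Then $A=3K$, $d(A)=3$ and $g(A)=7$.

*Case 3: $K$ is torsion.* The lattice is even, and it is indefinite by (2.1). So it contains a hyperbolic plane, and hence a forward class $L$ with $L^2=2q+2$. Then $A^2=2q+2$, $d(A)=q+1$ and $g(A)=q+2$.

*Case 4: $K=kf$, with $f$ primitive, $f^2=0$ and $k\ge1$.* By unimodularity there is a class $L$ with $L\cdot f=1$. We have $L^2\equiv K\cdot L=k\pmod2$, and adding $f$ to $L$ changes $L^2$ by 2.

We may therefore arrange that $s=L^2$ is the least non-negative integer with $s\equiv k\pmod 2$ and $k+s\ge2q+2$. Then $s\le3$. Since $L^2\ge0$ and $L\cdot f>0$, the class $L$ lies in the closure of the forward cone. Finally,
$$A^2=2k+s>0,\qquad d(A)=\tfrac12(k+s)\ge q+1,\qquad 2g(A)=3k+s+2\le3k+5 .$$
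This completes the proof. ∎

*Proof of Corollary 2.* Blowing down changes neither $\pi_1$ nor $b^+$, so we may assume that $M$ is minimal. Since it is of general type, it is neither rational nor ruled. By parts 1 and 2 of Theorem 2, $\pi_1(M)$ is a quotient of the fundamental group of a closed surface of genus at most 15. ∎

**Remark 5.2.** Let $M_n$ be obtained from a rational elliptic surface by $n\ge3$ logarithmic transforms of multiplicity 2. It is a minimal Kähler surface with $b^+=1$ and $K^2=0$. Modulo torsion, $K$ is $n-2$ times the primitive class of a multiple fibre, and $H_1(M_n;\mathbb Z)\cong(\mathbb Z/2)^{n-1}$. So $\operatorname{rk}\pi_1(M_n)\ge k+1$, where $k=n-2$.

Thus Corollary 2 has no analogue when $K^2=0$, and the bound in part 4 of Theorem 2 is optimal up to a constant factor. We do not expect the constant 30 to be optimal.

**Remark 5.3.** In general type, the bound for complements can also be stated without reference to $[\omega]$. Suppose that $M$ is minimal with $K^2>0$ and $b_1=0$. Let $D$ be an embedded symplectic surface, none of whose components is a sphere of square $-2$.

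Then $K$ is positive on every component of $D$. This follows from Lemma 2.1 for components of non-negative square, and from adjunction and minimality for the others. So $(2K,D)$ is admissible, and Theorem 4.4 gives
$$\operatorname{rk}\pi_1(M\setminus D)\le 6K^2+2+2K\cdot D\le 56+2K\cdot D .$$
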